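\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{recollection}[theorem]{Recollection}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Sq}{\mathrm{Sq}}
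\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\cofib}{\operatorname{cofib}}

\begin{document}

\title{Many vector fields on every smooth affine quadric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a regular quadratic form of dimension $N$ over a field of characteristic zero, and let $v$ be the $2$-adic valuation of $N$. We prove that the quadric $q=1$ has at least $2v-1$ independent vector fields unless $N=4$ or $8$. This is within two of Adams' number for the real sphere, and equals it when $v\equiv 1,2 \pmod 4$. Over a nonreal field the number of vector fields is exponential in $v$, whatever the form. In particular, if $-1$ is a square, then every quadric with $16\mid N$ and $N\neq 16$ has more vector fields than the real sphere. Over fields containing $\C$, and for $N$ not a power of $2$, one four-dimensional subform of square discriminant already gives $2^v-1$ vector fields, which is optimal. The proofs construct Thom classes on projective spaces with coefficients in the ring spectrum obtained by freely killing the hyperbolic plane.
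\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two numbers appear in the history of vector fields on the sphere $S^{N-1}$. Let $v$ be the $2$-adic valuation of $N$, write $v=4d+c$ with $0\le c\le 3$, and put $\rho(N)=8d+2^c$. The Hurwitz--Radon matrices give $\rho(N)-1$ independent vector fields, and Steenrod and Whitehead \cite{SW51} showed that there are at most $2^v-1$. The first number is linear in $v$ and the second is exponential. Adams \cite{Ada62} proved that the first one is correct.

Now let $q=\sum_{i=1}^N a_ix_i^2$ be a regular quadratic form over a field $k$ of characteristic zero. Denote by $\Span Q^o$ the largest rank of a trivial direct summand of the tangent bundle of the affine quadric $Q^o=\{q=1\}$. Ananyevskiy and Levine \cite{AL25} studied when this number is positive, and M\"uller \cite{Mue26} gave explicit formulas on spheres. Ananyevskiy and Fasel asked for its value in general and proved, among other things, the following.

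\begin{thmintro}[\cite{AF26}]
If $N$ is odd, then $\Span Q^o$ is $0$ or $N-1$. If $N=4$, then $Q^o$ is parallelizable if and only if the discriminant of $q$ is a square or $-a_1$ is a product of an even number of nonzero values of $q$.
\end{thmintro}

For even $N$ there is one obvious vector field. The Hurwitz--Radon construction gives more only for special forms, and the case $N=4$ shows that this restriction can matter. One may also forget $q$ and use only that $(x_1,\dots,x_N)$ is a unimodular row. Gant and Williams \cite{GW25} determined the free summands of the universal row over $\overline{\QQ}$, a problem that goes back to Raynaud \cite{Ray68}. This gives at most $v$ vector fields, and requires divisibility of $N$ by odd primes as well.

Our first result is that, outside two dimensions, every quadric has essentially as many vector fields as the real sphere (Theorem~\ref{thm:all} and Proposition~\ref{prop:real} below).

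\begin{thmintro}\label{intro:all}
If $N\neq 4,8$, then $\Span Q^o\ge 2v-1$ for every $k$ and every $q$. If moreover $q$ is positive definite at some ordering of $k$, then $\Span Q^o\le 2v+1$, and $\Span Q^o=2v-1$ when $v\equiv 1,2\pmod 4$.
\end{thmintro}

When $-1$ is a sum of squares the picture changes completely, again for all forms at once (Theorem~\ref{thm:nonreal}). Let $F_1=F_2=1$, $F_3=2,\dots$ be the Fibonacci numbers. Recall that the level of a nonreal field is a power of $2$.

\begin{thmintro}\label{intro:nonreal}
Let $k$ have level $2^{a-1}$ and let $N$ be even. For every $q$,
\[
\Span Q^o\ge \min\bigl(F_{\lfloor (v-1)/a\rfloor+3},\,N/2\bigr)-1 .
\]
If $-1$ is a square in $k$ and $N\neq 4,8,16$, then $\Span Q^o\ge 2F_{v+1}-1$.
\end{thmintro}

\noindent
One has $2F_{v+1}>\rho(N)$ for all $v\ge4$. For example, if $N=3\cdot2^{10}$, then the real sphere has $19$ vector fields. Every quadric of this dimension has at least $19$, and at least $177$ if $\sqrt{-1}\in k$.

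Finally, a small amount of structure in $q$ is enough to reach the Steenrod--Whitehead number (Theorem~\ref{thm:exact} and Proposition~\ref{prop:upper}).

\begin{thmintro}\label{intro:exact}
Suppose that $\C\subseteq k$, that $N$ is not a power of $2$, and that $q$ has a four-dimensional subform of square discriminant. Then $\Span Q^o\ge 2^v-1$. If $q$ is anisotropic, then the quadric $\{q=t\}$ over $k(t)$ has span exactly $2^v-1$.
\end{thmintro}

\noindent
Such a subform exists whenever the first higher Witt index of $q$ is at least $2$. By the pigeonhole principle applied to the square classes $a_ia_j$, it also exists in every anisotropic form over $\C((t_1))\cdots((t_n))$ with $\binom N2\ge 2^n$.

Together these results give a dichotomy. The least span of a quadric of dimension $N-1$ over an extension of $k$ is $2v+O(1)$ if $k$ is formally real, and is exponential in $v$ otherwise.

The proofs start from the reformulation of the problem in terms of Thom complexes, due to James and Atiyah \cite{Ati61}. We transport it to algebraic geometry using the Freudenthal theorem of Asok--Bachmann--Hopkins \cite{ABH}, which is the reason for our hypothesis on the characteristic. The main observation is that each of the $N/2$ binary summands of $q$ allows us to kill the hyperbolic plane $h$ once in the coefficients. Idempotents in the style of J.~Smith \cite[Appendix~C]{Rav92} then let us work in the associative ring $\Y$ obtained by freely killing $h$. This ring is a motivic version of Mahowald's $y(1)$ \cite{Mah79}, and it no longer depends on $q$. Theorem~\ref{intro:all} comes from a transfer argument and the divisibility of certain Euler classes in $\Y$. Theorems~\ref{intro:nonreal} and~\ref{intro:exact} come from extending powers of a Thom class. The models for this step are Oka's extension of powers of self-maps \cite{Oka83} and the argument of Hopkins and Smith \cite{HS98} that makes a power of a self-map central.

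We do not compute the span of every individual quadric. Even the extreme case leaves the following open.

\begin{question}
Is the least span equal to $\rho(N)-1$ over formally real fields when $v\equiv0,3\pmod 4$ and $N\ne 8$? Is it bounded below by a constant multiple of $2^v$ over a given nonreal field?
\end{question}

\subsection*{Notations}
\leavevmode\\[3pt]
\begin{tabular}{l|l}
$k$ & a field of characteristic zero\\
$q$, $N$, $v$ & a regular quadratic form, its dimension $N\ge 2$, and $v=v_2(N)$\\
$Q^o$ & the affine quadric $\{q=1\}$\\
$\SH(B)$, $\one$ & the stable motivic homotopy category of $B$ and its unit\\
$[a]$, $\eta$, $\langle a\rangle$ & the usual elements of $\K^{\mathrm{MW}}_*(k)=\bigoplus_n\pi_{-n,-n}\one$\\
$h$, $M$ & $h=1+\langle-1\rangle=2+\eta[-1]$ and the cofibre $M=\one/h$\\
$\xi$ & the class $[\OO(1)]-1$ in $\K_0$ of a projective space\\
\end{tabular}

\section{Preliminaries on Thom classes and Euler classes}

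\begin{recollection}\label{rec:basic}
Let $B$ be smooth over $k$. A class $\zeta\in\K_0(B)$ determines, up to equivalence, an invertible object $\Sigma^\zeta\one\in\SH(B)$, additively in $\zeta$ \cite[\S16.2]{BH21}. For $C\in\SH(k)$ we put
\[
C^\zeta(B):=[\one,\Sigma^\zeta C]_{\SH(B)}=[\Th(-\zeta),C]_{\SH(k)} .
\]
If $C$ is $m$-connective in the homotopy $t$-structure, then this group vanishes for $m+\operatorname{rank}\zeta>\dim B$.

The zero section of a vector bundle $V$ gives the Euler class $e(V)\colon\one\to\Sigma^V\one$. It is multiplicative in $V$, and is zero if $V$ has a nowhere vanishing section. For $p\colon V\setminus0\to B$ there is a cofibre sequence
\begin{equation}\label{eq:gysin}
\Sigma^{-V}C\xrightarrow{e(V)}C\to p_*p^*C .
\end{equation}

A \emph{ring} is a homotopy associative and unital motivic ring spectrum. Since $\SL_n(k)$ is generated by elementary matrices, its elements act trivially on the cohomology groups considered below.
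\end{recollection}

\begin{definition}
A \emph{pointed spectrum} is a spectrum $C$ with a map $\one\to C$, called its unit. Let $\zeta\in\K_0(\PP^{r-1})$ have rank zero. A \emph{$C$-Thom class} of $\zeta$ is an element of $C^\zeta(\PP^{r-1})$ whose value at the base point $(1:0:\dots:0)$ is the unit. The value is only defined up to $\GW(k)^\times$, and we rescale without comment.
\end{definition}

\begin{lemma}\label{lem:group}
If $R$ is a ring, then the classes $\zeta$ that have an $R$-Thom class form a subgroup of $\K_0(\PP^{r-1})$.
\end{lemma}
\begin{proof}
A product of Thom classes is a Thom class. Let $u$ be a Thom class of $\zeta$. On each standard affine chart $u$ is a constant in $\pi_{0,0}R$. This constant is invertible on the first chart, hence on all charts, because they have a common rational point. So multiplication by $u$ is an equivalence $R\to\Sigma^\zeta R$. Its inverse gives a Thom class of $-\zeta$.
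\end{proof}

\begin{definition}
For a quadratic \'etale $k$-algebra $L$, let $S^L$ be the pointed spectrum $\cofib(\Sigma^\infty_+\Spec L\to\one)$. Let $\pi\colon\Gm\to\Gm$ be the double cover $z=t^2$, and let $f\colon\Gm\to\Spec k$ be the structure map. Put $S^\pi:=\cofib(\pi_\#\one\to\one)\in\SH(\Gm)$. The fibres of $S^\pi$ at rational points are the spectra $S^L$.
\end{definition}

\begin{lemma}\label{lem:moore}
There is a pointed equivalence $f_*S^\pi\simeq M$. In particular, there is a pointed map $M\to S^L$ for every $L$.
\end{lemma}
\begin{proof}
The spectra $f_*\one$ and $f_*\pi_\#\one\simeq f_*\pi_*\one$ are both $\one\oplus\Sigma^{-1,-1}\one$, with bases $1,[z]$ and $1,[t]$ respectively. The map between them is the transfer in Milnor--Witt $\K$-theory, which is given by (cf.\ \cite[\S4]{AF26})
\[
1\mapsto\langle2\rangle(2+\eta[z]),\qquad [t]\mapsto\langle2\rangle[-z]=\langle2\rangle\bigl([-1]+\langle-1\rangle[z]\bigr).
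\]
The coefficient of $[z]$ in the second expression is invertible. Coning off $[t]$ therefore leaves a single sphere, on which $[z]$ becomes $-\langle-1\rangle[-1]=[-1]$. The first expression then becomes $\langle2\rangle h$, which proves the equivalence. For the last claim, restrict the counit $f^*M\to S^\pi$ to a rational point.
\end{proof}

\section{A digression on the James construction}

Let $\Y$ be the free $\mathbb{E}_1$-algebra on the pointed spectrum $M$. Then $h=0$ in $\pi_{0,0}\Y$. Filter $M$ by $\one\to M$. The free algebra inherits the James filtration $\one=J_0\to J_1\to\cdots\to\Y$, whose associated graded is the free algebra on $M/\one=S^1$. Thus $J_i/J_{i-1}=S^i$, and $\Y$ is connective.

A quadric will provide coefficients in a smash power of $M$, which is not a ring. The purpose of this section is to show that we may use $\Y$ instead.

\begin{lemma}\label{lem:split}
Let $m=2^j-1$. Then there is a pointed map from $J_m$ to the $2$-localization $M^{\wedge m}_{(2)}$.
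\end{lemma}
\begin{proof}
Let $W$ be the standard representation of the algebraic group $\GL_2$ over $\FF_2$. All the binomial coefficients $\binom mi$ are odd, so the natural map $\Gamma^mW\to\mathrm{Sym}^mW$ is an isomorphism. Using its inverse we obtain an equivariant projector
\[
\Pi\colon W^{\otimes m}\to\mathrm{Sym}^mW\to\Gamma^mW\to W^{\otimes m}.
\]
The $i$-th weight space of $W^{\otimes m}$ is the permutation module on the $i$-element subsets of $\{1,\dots,m\}$. On it, $\Pi$ sends each subset to the sum of all of them.

The map $\FF_2[\Sigma_m]\to\operatorname{End}_{\GL_2}(W^{\otimes m})$ is surjective \cite{DP76}. A suitable power of a preimage of $\Pi$ is idempotent and still maps to $\Pi$. It lifts to an idempotent $\varepsilon\in\Z_{(2)}[\Sigma_m]$, because $\QQ$ is a splitting field for $\Sigma_m$ \cite[\S30]{CR81}.

Let $M'$ be the summand of the filtered spectrum $M^{\wedge m}_{(2)}$ defined by $\varepsilon$. The $i$-th graded piece of $M^{\wedge m}$ is a sum of copies of $S^i$ indexed by the $i$-element subsets, and $\Sigma_m$ permutes them up to sign. On this piece $\varepsilon$ is an idempotent matrix over $\Z_{(2)}$ that reduces to $\Pi$. Its image is therefore free of rank one, generated by a vector with $\binom mi$ odd entries.

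The multiplication $M^{\wedge m}\to J_m$ is filtered, and is $\pm1$ on each copy of $S^i$. As $\binom mi$ is odd, the composite $M'\to(J_m)_{(2)}$ is an equivalence on every graded piece, hence an equivalence. Its inverse gives the required map.
\end{proof}

\begin{proposition}\label{prop:descend}
Let $N$ be even, $j\ge1$, $m=2^j-1$ and $r\le 2^j$. If $N\xi$ has a $\Y$-Thom class on $\PP^{r-1}$, then it has an $M^{\wedge m}$-Thom class.
\end{proposition}
\begin{proof}
The spectrum $\Y/J_m$ is $(m+1)$-connective and $\dim\PP^{r-1}\le m$, so the Thom class lifts to $J_m$. The lift is a Thom class because $\pi_{0,0}J_m=\pi_{0,0}\Y$. By Lemma~\ref{lem:split} and compactness, there is a class in $(M^{\wedge m})^{N\xi}(\PP^{r-1})$ whose value at the base point is an odd integer. It remains to find a class whose value is a power of $2$.

For this we may assume that $k=\QQ$ and, enlarging $r$, that $r$ is odd. The spectrum $M^{\wedge m}[1/2]$ lies in the minus part of $\SH(\QQ)[1/2]$. Real realization identifies this part with the category of spectra with $2$ inverted \cite{Bac18}. The space $\R\PP^{r-1}$ has the $\Z[1/2]$-homology of a point, and $N\xi$ is orientable on it. So the inclusion of the bottom cell $\one\to\Th(-N\xi)$ is an equivalence in the minus part, and the claim follows.
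\end{proof}

\section{From Thom classes to vector fields}

\begin{recollection}\label{rec:stiefel}
Let $V_r=\GL_N/\GL_{N-r}$ and $P_r=\Sigma^{1,1}(\PP^{N-1}/\PP^{N-r-1})$. Williams \cite{Wil12} constructed maps of motivic spaces $P_r\to V_r$. They are compatible with the projections $P_r\to P_1$ and $V_r\to V_1\simeq\A^N\setminus0$, and $P_1\to V_1$ is an equivalence \cite[\S5]{Gan25}.

We also use \cite[Theorem~1]{ABH}. It states that if a pointed motivic space $\mathcal X$ is weakly $S^{p,w}$-cellular with $p-w\ge2$ and $w\ge2$, then the fibre of $\mathcal X\to\Omega^{2,1}\Sigma^{2,1}\mathcal X$ is weakly $S^{b,2w}$-cellular, where $b=\min(2p-1,p+2w-1)$. In particular this fibre is $(b-2w-1)$-connected.

The space $P_r$ is weakly $S^{2c+1,c+1}$-cellular with $c=N-r$. For $c\ge2$, apply the theorem to $P_r$ and to its $\PP^1$-suspensions. We find that the fibre of $P_r\to\Omega^\infty\Sigma^\infty P_r$ is $(2c-2)$-connected. Let $X$ be smooth of dimension $N-1$, with $N\ge 4$. Obstruction theory shows that the stabilization map
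\[
[X_+,P_r]\to[\Sigma^\infty_+X,\Sigma^\infty P_r]
\]
is surjective if $2r\le N$, and bijective if $r=1$.
\end{recollection}

Let $N$ be even. Choose a decomposition $q=q_1\perp\dots\perp q_{N/2}$ into binary forms, let $L_i$ be the discriminant algebra of $q_i$, and put
\[
\Phi:=S^{L_1}\wedge\dots\wedge S^{L_{N/2}} .
\]

\begin{theorem}\label{thm:reduction}
Let $N\ge4$ be even and let $2r\le N$. If $N\xi$ has a $\Phi$-Thom class on $\PP^{r-1}$, then $\Span Q^o\ge r-1$.
\end{theorem}
\begin{proof}
Let $x\colon Q^o\to\A^N\setminus0$ be the inclusion, and let $\phi\colon Q^o_+\to S^{2N-1,N}$ be its stable class. We first extend $\phi$ to $Q^o_+\wedge\Phi$.

Let $C_i=\{q_i=0\}\subseteq\A^2$ and $T_i=\A^2/(\A^2\setminus C_i)$. Consider the map $T_i\to\A^2/(\A^2\setminus0)=S^{4,2}$. Over $L_i$ the cone $C_i$ contains a line $\ell$ through the origin, so this map factors through
\[
\A^2/(\A^2\setminus\ell)\to\A^2/(\A^2\setminus0).
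\]
The latter is a suspension of the Euler class of a trivial line bundle, hence is null. By adjunction, $T_i\to S^{4,2}$ is null on $T_i\wedge(\Spec L_i)_+$, so it extends to $T_i\wedge S^{L_i}$.

Put $U=\A^N\setminus\prod C_i$, pointed at a rational point. Then $\bigwedge T_i=\Sigma U$. Smashing the extensions together shows that the stable class of $U\to\A^N\setminus0$ extends to $U\wedge\Phi$. Since $q$ vanishes on $\prod C_i$, we have $Q^o\subseteq U$. This gives the extension of $\phi$.

Composing with the Thom class $\Th(-N\xi)\to\Phi$, we obtain a map
\[
Q^o_+\wedge\Th(-N\xi)\to S^{2N-1,N}
\]
that restricts to $\phi$ on the bottom cell. By Atiyah duality, the dual of $\Th(-N\xi)$ is the Thom spectrum of $N\xi-T_{\PP^{r-1}}=(N-r)[\OO(1)]+1-N$. Moreover $\PP^{N-1}/\PP^{N-r-1}$ is the Thom space of $\OO(1)^{N-r}$ over $\PP^{r-1}$. So our map is adjoint to a stable map $Q^o_+\to P_r$. The inclusion of the bottom cell is dual to the projection $P_r\to P_1$, up to a unit of $\GW(k)$. After rescaling, our map is thus a stable lift of $\phi$ to $P_r$.

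By Recollection~\ref{rec:stiefel}, $x$ lifts up to $\A^1$-homotopy to $P_r$, and hence to $V_r$. The tangent bundle of $Q^o$ is the pullback under $x$ of the tautological quotient bundle of rank $N-1$ on $\A^N\setminus0$. On the affine variety $V_r$ this bundle has a trivial summand of rank $r-1$. Hence the classifying map of $T_{Q^o}$ lifts to $B\GL_{N-r}$. We conclude by affine representability of vector bundles \cite[Theorem~1]{AHW17}.
\end{proof}

\begin{corollary}\label{cor:criterion}
Let $N\ge4$ be even and let $r\le\min(2^v,N/2)$. If $2^v\xi$ has a $\Y$-Thom class on $\PP^{r-1}$, then $\Span Q^o\ge r-1$ for every form $q$ of dimension $N$.
\end{corollary}
\begin{proof}
The number $\min(2^v,N/2)$ is a power of $2$; write it as $m+1$. By Lemma~\ref{lem:group} and Proposition~\ref{prop:descend}, the class $N\xi$ has an $M^{\wedge m}$-Thom class. As $m\le N/2$, Lemma~\ref{lem:moore} gives a pointed map $M^{\wedge m}\to\Phi$. Now apply Theorem~\ref{thm:reduction}.
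\end{proof}

\section{Vector fields over an arbitrary field}

We construct Thom classes from the vanishing of Euler classes. The first step produces a supply of Euler classes that vanish in $\Y$.

\begin{lemma}\label{lem:square}
For every line bundle $\ell$ on a smooth scheme $B$, the class $e(\ell^{\otimes2})$ is divisible by $e(\ell)^2$ in $\Y$-cohomology.
\end{lemma}
\begin{proof}
The squaring map $\ell\to\ell^{\otimes2}$ preserves the zero section and its complement. It induces a class $s\in\one^{[\ell^{\otimes2}]-[\ell]}(B)$ with $e(\ell^{\otimes2})=s\cdot e(\ell)$. Over $\ell\setminus0$ the bundle $\ell$ is trivial, and $s$ becomes the degree of the map $y\mapsto y^2$. This degree is $h$, which vanishes in $\Y$. By \eqref{eq:gysin}, the image of $s$ in $\Y$-cohomology is divisible by $e(\ell)$.
\end{proof}

\begin{proposition}\label{prop:double}
Let $V$ be a vector bundle of rank $d\ge1$ on $B=\PP^{r-1}$, and let $\zeta\in\K_0(B)$ be a class that vanishes on $V\setminus0$. If $e(V)^2=0$ in $\Y$-cohomology, then $2\zeta$ has a $\Y$-Thom class.
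\end{proposition}
\begin{proof}
Let $p\colon B'=(V\oplus V)\setminus0\to B$ be the projection, and let $s_1,s_2$ be the tautological sections of $V$ over $B'$. Choose a rational point $b'\in B'$ over the base point $b\in B$ such that $s_2(b')=0$.

We first construct a class in $M^{2\zeta}(B')$ with value $1$ at $b'$. We keep the notation $\pi$ for the double cover $z=t^2$ of $B'\times\Gm$. On the source of $\pi$, consider the zero scheme of the section $s_1+ts_2$. It is disjoint from its image under $t\mapsto-t$, because $s_1$ and $s_2$ have no common zero. So $\pi$ maps it isomorphically onto a closed subscheme $i\colon Z\to B'\times\Gm$. In particular $\pi$ has a section over $Z$. The open complement $U$ of $Z$ contains $b'\times\Gm$.

On $\pi^{-1}U$ the bundle $V$ has a nowhere vanishing section, so $\zeta$ vanishes there. Since $\pi_*\OO\cong\OO^2$, we get
\[
2\zeta=\pi_*\pi^*\zeta=0\quad\text{in }\K_0(U).
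\]
Choose an equivalence $u\colon\one\to\Sigma^{2\zeta}\one$ over $U$. After multiplying it by an automorphism of $\one$ pulled back from $\Gm$, we may assume that it is the identity over $b'\times\Gm$.

The obstruction to extending $u$ over $Z$ is a class with coefficients in $i^!\Sigma^{2\zeta}\one$. Since $S^\pi$ is dualizable, we have $i^!\Sigma^{2\zeta}S^\pi\simeq i^!\Sigma^{2\zeta}\one\wedge i^*S^\pi$. The unit $\one\to i^*S^\pi$ is null, because $\pi$ has a section over $Z$. So the obstruction dies when we pass to coefficients in $S^\pi$, and the image of $u$ extends to $B'\times\Gm$. By Lemma~\ref{lem:moore} and smooth base change, this extension is a class $u'\in M^{2\zeta}(B')$ with value $1$ at $b'$.

We now descend to $B$. By \eqref{eq:gysin}, $p_*\one$ is the cofibre of $e(V\oplus V)$, and $u'$ is a map $\one\to\Sigma^{2\zeta}p_*\one\wedge M$. The hypothesis on $e(V)^2$ says that the unit $\one\to\Y$ extends to a map $g\colon p_*\one\to\Y$ in $\SH(B)$. Composing $u'$ with $g$, with $M\to\Y$, and with the multiplication of $\Y$, we obtain a class in $\Y^{2\zeta}(B)$.

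It remains to find its value at $b$. The fibre of $p_*\one$ at $b$ is $\one\oplus S^{1-4d,-2d}$, where the projection to $\one$ is evaluation at $b'$. Since $\Y$ is connective, $\pi_{1-4d,-2d}\Y=0$. So $g$ is given at $b$ by evaluation at $b'$, and the value is $1$.
\end{proof}

\begin{theorem}\label{thm:all}
For $v\ge1$, the class $2^v\xi$ has a $\Y$-Thom class on $\PP^{2v-1}$. Consequently $\Span Q^o\ge2v-1$ for every form $q$ of dimension $N\neq4,8$.
\end{theorem}
\begin{proof}
Put $\xi_i=[\OO(2^i)]-1$, so that $\xi_0=\xi$, and give $\xi_i$ the weight $2^i$. We have
\[
2\xi_i=\xi_{i+1}-\xi_i^2 .
\]
Thus twice a nonconstant monomial in the $\xi_i$ is a difference of two monomials of strictly larger weight. By induction, $2^{v-1}\xi$ is an integral combination of monomials of weight at least $v$. In view of Lemma~\ref{lem:group}, it suffices to find a Thom class of $2\zeta$ for each such monomial $\zeta=\xi_{i_1}\cdots\xi_{i_d}$.

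Put $V=\OO(2^{i_1})\oplus\dots\oplus\OO(2^{i_d})$. The Koszul complex shows that $\zeta$ vanishes on $V\setminus0$. Euler classes come from the sphere spectrum, so they commute with all $\Y$-cohomology classes up to units. Lemma~\ref{lem:square} therefore shows that $e(\OO(2^i))$ is divisible by $e(\OO(1))^{2^i}$, and that $e(V)^2$ is divisible by $e(\OO(1))^{2v}$. The last class is zero, because $\OO(1)^{2v}$ has a nowhere vanishing section on $\PP^{2v-1}$. Proposition~\ref{prop:double} gives the Thom class.

The bound on the span is empty for odd $N$. For $N=2$ the tangent bundle is a trivial line bundle. For all other $N\neq4,8$ we have $2v\le\min(2^v,N/2)$, and Corollary~\ref{cor:criterion} applies.
\end{proof}

\section{Vector fields over nonreal fields}

In a commutative ring of characteristic $2$, the square of a Thom class extends to a projective space with twice as many cells. The ring $\Y$ is not commutative, so we also keep track of the range in which a Thom class is central.

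Let $R$ be a ring, let $n$ be even, and let $B$ be a smooth scheme over a projective space. Put $\Lambda=\Sigma^{n\xi}\one\in\SH(B)$. The symmetry of $\Lambda\wedge\Lambda$ is induced by a constant matrix of determinant $1$, so it is the identity. A class $u\in R^{n\xi}(B)$ therefore defines two commuting operators $l_u,r_u\colon R\to\Lambda\wedge R$, given by left and right multiplication.

\begin{definition}
The class $u$ is \emph{central} if $l_u$ and $r_u$ are homotopic in $\SH(B)$.
\end{definition}

Centrality is preserved by pullback, and classes that come from the sphere spectrum are central.

\begin{proposition}\label{prop:step}
Let $R$ be a ring and let $c\geq 2$ be an integer that is zero in $\pi_{0,0}R$. Let $n$ be even and let $1\le s\le r\le2s$. If $s=r$, assume that $[-1]$ is zero in $R$. Suppose that $u$ is an $R$-Thom class of $n\xi$ on $\PP^{r-1}$ whose restriction $w$ to $\PP^{s-1}$ is central. Then $u^c$ is central, and it extends to a Thom class of $cn\xi$ on $\PP^{r+s-1}$.
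\end{proposition}
\begin{proof}
Put $\delta=l_u-r_u$. Since $r\le2s$, there are disjoint linear subspaces $Z_1,Z_2\subseteq\PP^{r-1}$ of codimension $s$, which are empty if $r=s$. The complement of $Z_j$ is a vector bundle over a linear subspace of dimension $s-1$, and this subspace is a translate of $\PP^{s-1}$ under $\SL_r(k)$. So $u$ is central on the complement of $Z_j$, that is, $\delta$ is null there.

By localization, $\delta$ factors through an object supported on $Z_1$, and also through an object supported on $Z_2$. There are no nonzero maps between such objects, so $\delta^2=0$. Therefore
\[
l_{u^c}=(r_u+\delta)^c=r_u^c+c\,r_u^{c-1}\delta=r_{u^c},
\]
and $u^c$ is central.

Now write the homogeneous coordinates of $\PP^{r+s-1}$ as $(y,y')\in\A^r\times\A^s$. The open sets $U=\{y\neq0\}$ and $U'=\{y'\neq0\}$ are vector bundles over $\PP^{r-1}$ and $\PP^{s-1}$, compatibly with $\OO(1)$. Pull $u$ back to $U$ and $w$ back to $U'$. By the Mayer--Vietoris sequence, it suffices to show that $u^c=w^c$ on $U\cap U'$.

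As a scheme over $\PP^{s-1}$, the intersection $U\cap U'$ is $V\setminus0$ for $V=\OO(1)^r$. It has the section $y=(y',0)$, on which $u$ and $w$ agree. Let $\mathcal S$ be the resulting pointed space over $\PP^{s-1}$. Then $u=w+\theta$, where $\theta$ is a reduced cohomology class of $\mathcal S$.

We claim that $\theta^2=0$. The square is computed using the reduced diagonal $\mathcal S\to\mathcal S\wedge\mathcal S$. After pulling back to a Jouanolou torsor of $\PP^{s-1}$, the section splits $V$ as $\OO\oplus V'$, and
\[
\mathcal S\simeq\Gm\wedge\Th(V').
\]
Stably, the reduced diagonal of $\Gm$ is $[-1]$ \cite[Chapter~3]{Mor12} and that of $\Th(V')$ is $e(V')$. So the reduced diagonal of $\mathcal S$ is $[-1]\,e(V')$ up to a unit. If $s<r$, then $e(V')=0$, because the rank $r-1$ of $V'$ exceeds $\dim\PP^{s-1}$. If $s=r$, then $[-1]$ acts trivially on $R$. This proves the claim.

Finally $w$ is central, so it commutes with $\theta$. Hence $u^c=w^c+c\,w^{c-1}\theta=w^c$.
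\end{proof}

\begin{lemma}\label{lem:start}
The class $2\xi$ has a $\one$-Thom class on $\PP^1$.
\end{lemma}
\begin{proof}
The complements of the zero sections in $\OO(1)$ and $\OO(-1)$ are isomorphic over $\PP^1$. Hence $\Sigma^{\OO(1)}\one\simeq\Sigma^{\OO(-1)}\one$. It remains to note that $[\OO(1)]+[\OO(-1)]=2$ in $\K_0(\PP^1)$.
\end{proof}

\begin{theorem}\label{thm:nonreal}
Let $k$ have level $2^{a-1}$.
\begin{enumerate}
\item For $j\ge0$, the class $2^{1+aj}\xi$ has a $\Y$-Thom class on $\PP^{F_{j+3}-1}$.
\item If $a=1$ and $v\ge 1$, then $2^v\xi$ has a $\Y$-Thom class on $\PP^{2F_{v+1}-1}$.
\end{enumerate}
Consequently the bounds of Theorem~\ref{intro:nonreal} hold.
\end{theorem}
\begin{proof}
The integer $c=2^a$ is zero in the Witt ring $\GW(k)/h$, hence in $\pi_{0,0}\Y$. Call a triple $(n,r,s)$ \emph{good} if $n\xi$ has a $\Y$-Thom class on $\PP^{r-1}$ that is central on $\PP^{s-1}$. By Lemma~\ref{lem:start}, the triples $(2,2,1)$ and $(2,2,2)$ are good. Proposition~\ref{prop:step} turns a good triple $(n,r,s)$ with $s<r\le2s$ into the good triple
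\[
(cn,\;r+s,\;r),
\]
which satisfies the same inequalities. Starting from $(2,2,1)$, we obtain the triples $(2^{1+aj},F_{j+3},F_{j+2})$. This proves (1).

If $a=1$, then $[-1]=h[\sqrt{-1}]$ is zero in $\Y$. So we may start from $(2,2,2)$ instead, and we obtain the triples $(2^v,2F_{v+1},2F_v)$. This proves (2).

For $N\ge4$ we now apply Corollary~\ref{cor:criterion}, taking $j=\lfloor(v-1)/a\rfloor$ in (1). The inequalities $F_{j+3}\le2^v$ and $2F_{v+1}\le2^v$ always hold, and $2F_{v+1}\le N/2$ unless $N=2,4,8,16$. The case $N=2$ is clear.
\end{proof}

\section{Subforms of square discriminant}

In this section $\C\subseteq k$, so that $h=2$ and $M=\one/2$. We show that two equal factors of $\Phi$ are enough to replace $\Y$ by a commutative ring.

\begin{recollection}\label{rec:tau}
Over $\C$ there is an element $\tau\in\pi_{0,-1}(\one^\wedge_2)$. The motivic Adams spectral sequence shows that $\pi_{0,-1}(\one/2)$ has order two and is generated by the image of $\tau$ \cite{DI10,HKO11}. Let $C\tau$ be the cofibre of $\tau\colon S^{0,-1}\to\one^\wedge_2$. Gheorghe proved that $R_\tau:=C\tau\wedge\one/2$ is an $\mathbb{E}_\infty$-ring \cite[\S5]{Ghe18}.
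\end{recollection}

\begin{lemma}\label{lem:tau}
For every quadratic \'etale $k$-algebra $L$, there is a pointed map $C\tau\to S^L\wedge S^L$ over $k$.
\end{lemma}
\begin{proof}
We work over $\C$. It suffices to show that the map
\[
M\simeq f_*S^\pi\to f_*(S^\pi\wedge S^\pi)
\]
is zero on $\pi_{0,-1}$. Indeed, the composite $\one_2^\wedge\to M\to f_*(S^\pi\wedge S^\pi)$ then extends to $C\tau$. We pull the adjoint of this extension back along the $k$-point of $\Gm$ that defines $L$.

Since $\pi^*S^\pi\simeq S^1$, there is a cofibre sequence
\[
\Sigma\pi_\#\one\simeq\pi_\#\one\wedge S^\pi\to S^\pi\to S^\pi\wedge S^\pi .
\]
The composite of its first map with the boundary map $S^\pi\to\Sigma\pi_\#\one$ is $\pm(1-\sigma)$, where $\sigma$ is the deck transformation $t\mapsto -t$.

The class $[t]\in\pi_{-1,-1}f_*\pi_\#\one$ thus gives an element of $\pi_{0,-1}f_*S^\pi$ that dies in $f_*(S^\pi\wedge S^\pi)$. Its boundary is $\pm([t]-[-t])$. This is nonzero, as its image in $\K_1^{\mathrm M}(\C(t))=\C(t)^\times$ is $-1$. We have found a nonzero element of the kernel, and $\pi_{0,-1}M$ has order two.
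\end{proof}

\begin{theorem}\label{thm:exact}
Let $\C\subseteq k$ and let $N$ be even. If $q$ has a four-dimensional subform of square discriminant, then $\Span Q^o\ge\min(2^v,N/2)-1$.
\end{theorem}
\begin{proof}
For $N=4$ this follows from Corollary~\ref{cor:criterion} and Theorem~\ref{thm:all}, so let $N\ge6$. In $R_\tau$ we have $2=0$ and $[-1]=2[\sqrt{-1}]=0$, and every class is central. Start from Lemma~\ref{lem:start} and apply Proposition~\ref{prop:step} repeatedly with $c=2$ and $s=r$. We find that $2^v\xi$, and hence $N\xi$, has an $R_\tau$-Thom class on $\PP^{2^v-1}$.

By hypothesis we can choose the binary forms $q_i$ so that $L_1\cong L_2$. Lemmas~\ref{lem:tau} and~\ref{lem:moore} give pointed maps
\[
R_\tau=C\tau\wedge M\to S^{L_1}\wedge S^{L_2}\wedge S^{L_3}\to\Phi .
\]
We conclude by Theorem~\ref{thm:reduction}.
\end{proof}

\appendix

\section{Two upper bounds}

This appendix supplies the upper bounds in Theorems~\ref{intro:all} and~\ref{intro:exact}. Both are adaptations of classical arguments.

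\begin{proposition}\label{prop:real}
If $q$ is positive definite at an ordering of $k$, then $\Span Q^o\le\rho(N)-1$. Here $\rho(N)-2v$ equals $1,0,0,2$ for $v\equiv0,1,2,3\pmod 4$.
\end{proposition}
\begin{proof}
Over the real closure of $k$, the form $q$ is a sum of squares. The existence of a given number of independent polynomial vector fields of bounded degree on the unit sphere is a first-order statement. By Tarski's principle such fields then exist over $\R$, and \cite{Ada62} applies. The last claim follows from the definition of $\rho$.
\end{proof}

The second bound follows \cite{SW51}. The idea of discarding anisotropic varieties is that of Vishik's isotropic motives \cite{Vis22}. We write $\Ch_*$ for Chow groups modulo $2$ and $\Sq$ for the total homological Steenrod operation \cite{Bro03}. The latter commutes with proper pushforward and with external products, and $\Sq[Y]=c(-T_Y)$ for smooth $Y$.

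\begin{proposition}\label{prop:upper}
Let $q$ be anisotropic over $k$. Then the quadric $\{q=t\}$ over $k(t)$ has span at most $2^v-1$.
\end{proposition}
\begin{proof}
Let $C=\{q=0\}\subseteq\A^N$. Let $Y\subseteq C$ be a subvariety of positive dimension, and let $\widetilde Y\to Y$ be a resolution of singularities. There is a rational map from $\widetilde Y$ to the projective quadric of $q$. By the theorems of Lang--Nishimura and Springer, every closed point of $\widetilde Y$ has even degree.

Applying this to curves, we see that the degree of zero-cycles defines a homomorphism $\epsilon\colon\Ch_*(C)\to\FF_2$, which we take to be zero in positive dimensions. Applying it to all $Y$, we see that $\epsilon\circ\Sq=\epsilon$. By the projective bundle theorem, $\epsilon$ extends to a map
\[
\epsilon\colon\Ch_*(C\times\PP^{r-1})\to\Ch_*(\PP^{r-1})=\FF_2[H]/(H^r).
\]
This map commutes with $\Sq$, with multiplication by $H$, and with restriction to the base point.

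Suppose that $\{q=t\}$ has $r-1$ independent vector fields. Its coordinate ring is the localization of $k[x_1,\dots,x_N]$ at the nonzero polynomials in $q$. Clearing denominators, we get polynomial maps $w_1,\dots,w_r\colon\A^N\to\A^N$ with $w_1(x)=x$. They are linearly independent outside finitely many fibres of $q\colon\A^N\to\A^1$.

Consider the section $\sum\lambda_iw_i(x)$ of $\OO(1)^N$ on $\A^N\times\PP^{r-1}$. The part of its zero locus that lies in $C\times\PP^{r-1}$ is open and closed in the zero locus. It therefore carries a localized top Chern class $\gamma\in\Ch_{r-1}(C\times\PP^{r-1})$. Over the base point $\gamma$ restricts to the vertex of $C$, so $\epsilon(\gamma)=[\PP^{r-1}]$.

The class $\gamma$ is the pullback, with supports, of the Thom class of $\OO(1)^N$. Naturality of the Steenrod operations gives
\[
\Sq\,\gamma=c\bigl(\OO(1)^N\bigr)\,c(-T_{\PP^{r-1}})\,\gamma=(1+H)^{N-r}\gamma .
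\]
Applying $\epsilon$, we obtain $(1+H)^{-r}=(1+H)^{N-r}$. Thus $(1+H)^N=1$ in $\FF_2[H]/(H^r)$, which means that $r\le2^v$.
\end{proof}

\end{document}
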